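# Convergence and approximation of formal CR mappings into real-analytic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a formal mapping from a real-analytic hypersurface which is not Levi-flat into a real-analytic set without complex curves converges. No finite type condition is imposed on the source, and both hypotheses are necessary. For generic sources of finite type, in any codimension, we prove that formal mappings into an arbitrary real-analytic set can be approximated to any order by convergent ones, and that they are determined by a jet of fixed order if the target contains no curve. An example in codimension two shows that convergence and approximation can fail when the source is of finite type only at generic points.

## §0. Introduction

Let $M\subset\mathbb C^N$ be a real-analytic generic submanifold and $M'\subset\mathbb C^{N'}$ a real-analytic set. Both pass through the origin and are regarded as germs there. Let $\rho(t,\bar t)$ be a real vector-valued function whose components generate the ideal of $M'$. A *formal mapping* $H:(\mathbb C^N,0)\to(\mathbb C^{N'},0)$ is a vector of formal power series without constant terms. It *sends $M$ into $M'$* if the series $\rho(H(Z),\overline{H(Z)})$ vanishes on $M$. We say that $M'$ *contains a curve* if some nonconstant holomorphic germ $(\mathbb C,0)\to(\mathbb C^{N'},0)$ takes its values in $M'$. Our first result settles the convergence problem when the source is a hypersurface.

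**Theorem 1.** *Let $M$ be a real-analytic hypersurface in $\mathbb C^N$, $N\ge2$, and let $M'\ne\{0\}$ be a real-analytic set in $\mathbb C^{N'}$. Then all formal mappings sending $M$ into $M'$ converge if and only if $M$ is not Levi-flat and $M'$ contains no curve.*

For a source of finite type (in the sense of Kohn and Bloom–Graham) and of any codimension, we describe all formal mappings, with no hypothesis on the target.

**Theorem 2.** *Let $M$ be a real-analytic generic submanifold of finite type at $0$, let $M'$ be any real-analytic set, and let $H$ be a formal mapping sending $M$ into $M'$. Then there are a holomorphic germ $\Phi:(\mathbb C^N\times\mathbb C^q,0)\to(\mathbb C^{N'},0)$ sending $M\times\mathbb C^q$ into $M'$ and a formal mapping $\hat u:(\mathbb C^N,0)\to(\mathbb C^q,0)$ such that $H(Z)=\Phi(Z,\hat u(Z))$.*

**Corollary 3.** *In the setting of Theorem 2, for every $l$ there is a holomorphic germ sending $M$ into $M'$ with the same $l$-jet at $0$ as $H$.*

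The same methods give finite determination.

**Theorem 4.** *Let $M$ be a real-analytic generic submanifold of finite type at $0$, and let $M'$ be a real-analytic set containing no curve. There is an integer $l$ such that any two formal mappings sending $M$ into $M'$ with the same $l$-jet at $0$ are equal.*

Theorem 1 might suggest that finite type at generic points is always enough. This is false in higher codimension.

**Theorem 5.** *There is a real-analytic generic submanifold $M\subset\mathbb C^3$ of codimension two, containing no curve and of finite type off a proper analytic subset, with the following properties.*

(a) *There is a divergent formal embedding of $M$ into a strictly pseudoconvex real-analytic hypersurface in $\mathbb C^4$.*

(b) *There is a formal embedding of $M$ into a real-analytic generic submanifold $M'\subset\mathbb C^4$ whose $1$-jet is not that of any holomorphic mapping sending $M$ into $M'$.*

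The convergence problem goes back to Chern and Moser [CM]. Baouendi, Ebenfelt and Rothschild [BER] proved convergence for hypersurfaces $M,M'$ in the same space when neither contains a curve. Meylan, Mir and Zaitsev [MMZ] treated finite type sources and real-algebraic targets. The most general earlier result is that of Lamel and Mir [LM2], following [LM1]. They proved that if $M$ is of finite type, a formal mapping converges unless it sends $M$ into the set of points through which $M'$ contains a curve. This gives Theorem 1 when $M$ is of finite type at $0$, so the new case is that of infinite type. There Kossovskiy and Shafikov [KS] found divergent formal equivalences between hypersurfaces that are not Levi-flat, and Juhlin and Lamel [JL] proved convergence for a class of mappings in equal dimensions. See [LM3] for a survey.

Corollary 3 is the CR analogue of Artin's theorem [Ar]. It was known for real-algebraic targets [MMZ], and in equal dimensions under rank conditions on the mapping [BMR], [S]. Finite determination in arbitrary codimension, without conditions on the mapping, was proved for spheres by Mir and Zaitsev [MZ] and for Nash targets by Lamel, Mir and Rond [LMR]; see also [LM4]. To my knowledge, Corollary 3 and Theorem 4 were open for general real-analytic targets.

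Several ideas below are borrowed. The formal deformations of §3 come from [LM2]. Segre chains with a free initial point come from [Z] and [MMZ], and descent along CR vector fields is used in [MMZ]. Lemma 6.2 is a version of a theorem of Malgrange [Ma], and Lemma 7.1 is modelled on an argument of Ax [Ax]. The example in §2 uses an irregular singular differential equation, as do those of [KS].

In §1 we fix notation and introduce analytic differentials, which measure divergence. In §2 we state the two results on which Theorems 1 and 2 rest, and prove Theorem 5. A reflection identity is proved in §3. Sources of finite type are treated in §§4–5, and hypersurfaces of infinite type in §§6–7.

## §1. Preliminaries and basic definitions

### §1.1. Complexification and Segre chains

We use normal coordinates $Z=(z,w)\in\mathbb C^n\times\mathbb C^d$ and $\zeta=(\chi,\tau)$, as in [BER, §1.2]. The complexification $\mathcal M$ of $M$ is given by $w=Q(z,\chi,\tau)$, or equivalently by $\tau=\bar Q(\chi,z,w)$. Both $(Z,\chi)$ and $(z,\zeta)$ are charts on $\mathcal M$, and $x$ denotes a point of $\mathcal M$.

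Let $R$ be the ring of formal series on $\mathcal M$ and $K$ its fraction field. Let $K_1,K_2\subset K$ be the fraction fields of $\mathbb C[[Z]]$ and $\mathbb C[[\zeta]]$. Conjugation is an involution of $K$ exchanging $K_1$ and $K_2$. A formal mapping $H$ sends $M$ into $M'$ exactly when $\rho(H(Z),\bar H(\zeta))=0$ in $R$. The proofs use only that $\rho$ is real and $M'=\{\rho=0\}$.

The vector fields
$$L_j=\partial_{\chi_j}+\bar Q_{\chi_j}\cdot\partial_\tau,\qquad \bar L_j=\partial_{z_j}+Q_{z_j}\cdot\partial_w\qquad(1\le j\le n)$$
are tangent to $\mathcal M$. The common constants of the $L_j$ in $K$ form the field $K_1$, and those of the $\bar L_j$ form $K_2$ (see [MMZ, §3.1]).

**Lemma 1.1.** *Let $F$ be a field with derivations $L_j$, let $F_0$ be their field of constants, and let $V$ be an $F_0$-vector space. Every $F$-subspace $W\subset V\otimes F$ that is stable under the $L_j$ is spanned by $W\cap V$.*

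*Proof.* Fix a basis of $V$. The space $W$ is spanned by its vectors of minimal support, normalized to have one coordinate equal to $1$. Applying $L_j$ to such a vector reduces the support, and hence gives $0$. ∎

Given $Z^0\in\mathbb C^N$ and $y=(\chi^1,z^1,\dots,\chi^j,z^j,\chi^{j+1})$, define the *Segre chain* $Z^0,\zeta^1,Z^1,\dots,Z^j,\zeta^{j+1}$ by
$$\zeta^i=(\chi^i,\bar Q(\chi^i,Z^{i-1})),\qquad Z^i=(z^i,Q(z^i,\zeta^i)).$$
Its *edges* $(Z^{i-1},\zeta^i)$ and $(Z^i,\zeta^i)$ are submersions from $(Z^0,y)$-space to $\mathcal M$. If $M$ is of finite type at $0$, then $y\mapsto Z^j(0,y)$ has generic rank $N$ for large $j$ [BER, Theorem 1.2.11].

### §1.2. Results used without proof

**(A)** (Płoski [P].) Let $\varphi(y)$, $\varphi(0)=0$, be a formal solution of a system of convergent equations $\sigma(y,\varphi)=0$. Then $\varphi=\Phi(y,\hat v(y))$, where $\hat v$ is formal, $\hat v(0)=0$, $\Phi$ is convergent, and $\sigma(y,\Phi(y,v))\equiv0$. Truncating $\hat v$ gives Artin's theorem.

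**(B)** (Gabrielov [G2]; see [BCR].) Let $\psi$ be a holomorphic map germ and $\mathfrak P$ the ideal of formal series vanishing on $\psi$. If the dimension of $\mathfrak P$ equals the generic rank of $\psi$, then $\mathfrak P$ is generated by convergent series.

**(C)** (Milman [Mi].) If $\rho(\gamma(u),\bar\gamma(u'))=0$ for a nonconstant formal curve $\gamma$ through $0$, then $M'$ contains a curve.

**(D)** The Jacobian matrix of a prime ideal $\mathfrak p\subset\mathbb C[[y]]$ has rank $\operatorname{ht}\mathfrak p$ modulo $\mathfrak p$. Complete local domains with residue field $\mathbb C$ have finite normalization, and the completed tensor product of two of them is a domain. In such a domain, every nonzero element remains nonzero along some *arc*, that is, under some local homomorphism to $\mathbb C[[\varepsilon]]$.

**(E)** (See [K, §11].) A system $U'=\Gamma U$ over $\mathbb C((\varepsilon))$ has a Poincaré–Katz rank, which is a nonnegative rational number. It is invariant under gauge transformations, and is multiplied by $l$ when a series of order $l$ is substituted for $\varepsilon$. It vanishes exactly when the system is *regular singular*, that is, equivalent to one with at most a simple pole. Quotients of regular singular differential modules are regular singular.

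**(F)** (Briot–Bouquet; see [GS].) If $\Xi$ is convergent, every formal solution of $\varepsilon\eta'=\Xi(\varepsilon,\eta)$ with $\eta(0)=0$ converges.

### §1.3. Analytic differentials

For a set of variables $y$, let $\Omega_y$ be the vector space over $\operatorname{Frac}\mathbb C[[y]]$ generated by symbols $d\varphi$, $\varphi\in\mathbb C[[y]]$, subject to
$$d\big(\sigma(y,\varphi_1,\dots,\varphi_k)\big)=\sum_i\sigma_{t_i}(y,\varphi)\,d\varphi_i\tag{1.2}$$
for all $\sigma(y,t)$ convergent at $(0,\varphi(0))$. Thus $d$ is a derivation that kills the convergent series.

An *analytic derivation* is a map $D$ from $\mathbb C[[y]]$ to a field containing it which obeys the rule (1.2). Equivalently, it is a linear map on $\Omega_y$. Convergent vector fields act on $\Omega_y$ by $X(a\,d\varphi)=(Xa)\,d\varphi+a\,d(X\varphi)$. The chain rule shows that this is a well-defined flat connection.

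An analytic derivation $D$ with values in $\operatorname{Frac}\mathbb C[[y]]$ extends to $\mathbb C[[y,y']]$ by
$$D\Big(\sum\varphi_\alpha(y)y'^\alpha\Big)=\sum(D\varphi_\alpha)\,y'^\alpha.\tag{1.3}$$
The extension is analytic, since each $y'$-coefficient of $\sigma(y,y',\varphi)$ is a convergent function of $y$ and finitely many $\varphi_\alpha$. It kills $\mathbb C[[y']]$. Extending derivations in this way, we see that $\Omega_Z\otimes K$ and $\Omega_\zeta\otimes K$ inject into $\Omega_x$. The $L_j$ act on $\Omega_Z\otimes K$ through the factor $K$ alone, and likewise the $\bar L_j$ on $\Omega_\zeta\otimes K$.

**Lemma 1.4.** *If $d\varphi_1,\dots,d\varphi_k$ span a space of dimension $r$, then $\varphi=\Phi(y,\hat v(y))$, where $\Phi$ is convergent and $\partial_v\Phi$ has rank $r$ both generically and along $v=\hat v$. In particular, a series killed by all analytic derivations converges.*

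*Proof.* The $k-r$ linear relations among the $d\varphi_i$ follow from finitely many instances of (1.2). So there are further series $\psi$ and convergent equations $\sigma_i(y,\varphi,\psi)=0$, $1\le i\le c$, with two properties at the formal solution: $\partial_{(\varphi,\psi)}\sigma$ has rank $c$, and $\partial_\psi\sigma$ has rank at most $c-k+r$.

Apply (A) to $\sigma$ together with the minors of $\partial_\psi\sigma$ of size $c-k+r+1$. Both rank conditions then hold generically along the resulting family $(\Phi,\Psi)(y,v)$. Differentiating $\sigma=0$ in $v$ gives $k-r$ independent covectors annihilating $\partial_v\Phi$. Since $d\varphi=\partial_v\Phi\,d\hat v$, the rank along $\hat v$ is at least $r$. ∎

## §2. Statement of further results; an example

Theorem 2 will follow from the next result. It says that on a manifold of finite type, every analytic relation between a formal series in $Z$ and one in $\zeta$ comes from convergent relations satisfied by the first alone.

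**Theorem 2.1.** *Let $M$ be generic and of finite type at $0$. Let $f:(\mathbb C^N,0)\to(\mathbb C^k,0)$ be a formal mapping, and put $\mathfrak p=\{p\in\mathbb C\{Z,t\}:p(Z,f(Z))=0\}$. Suppose that $\sigma(x,t,s)$ is convergent, that $g(\zeta)$ is a formal mapping, and that*
$$\sigma(x,f(Z),g(\zeta))=0\quad\text{in }R.$$
*Then $\sigma(x,t,g(\zeta))\in\mathfrak p\,R[[t]]$.*

The new case of Theorem 1 is the following.

**Theorem 2.2.** *Let $M$ be a hypersurface which is not of finite type at $0$ and is not Levi-flat. If $M'$ contains no curve, then every formal mapping sending $M$ into $M'$ converges.*

**Example 2.3** (proof of Theorem 5). Define $M\subset\mathbb C^3$ by $r_1=r_2=0$, where
$$r_1=\operatorname{Im}w_1-|z|^2,\qquad r_2=\operatorname{Im}w_2-|w_2|^2|z|^4 .$$
Where $w_2\ne0$, the second equation reads $\operatorname{Im}(-1/w_2)=|z|^4$, so $M$ is of finite type there. With $\phi=z^2\chi^2$, the complexification is
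$$w_1=\tau_1+2iz\chi,\qquad w_2=\tau_2/(1-2i\phi\tau_2).$$

The divergent series $f(w)=\sum_{k\ge1}(k-1)!\,w^k$ satisfies $w^2f'=f-w$. Put $w_\theta=\tau_2/(1-2i\theta\phi\tau_2)$. Then $\partial_\theta\big(e^{-2i\theta\phi}f(w_\theta)\big)=-2i\phi e^{-2i\theta\phi}w_\theta$. Hence on $\mathcal M$
$$\frac{e^{-i\phi}f(w_2)-e^{i\phi}f(\tau_2)}{2i}=-\phi\int_0^1e^{i(1-2\theta)\phi}\,w_\theta\,d\theta .$$
The right side converges, and the left side is real on $M$. Let $c(Z,\bar Z)=O(|z|^4)$ be the real part of the right side at $\zeta=\bar Z$, and put $r_3=\operatorname{Im}(e^{-i|z|^4}t)-c$.

The divergent embedding $H(Z)=(Z,f(w_2))$ sends $M$ into $M'=\{r_1=r_2=r_3=0\}\subset\mathbb C^4$. This manifold lies in the hypersurface $r_1=r_2^2+r_3^2$, which is strictly pseudoconvex at $0$. This proves (a). Also $M$ contains no curve, since $r_1=0$ forces $z$ and $w_1$ to be constant on one, and then $r_2=0$ does the same for $w_2$.

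Suppose that a holomorphic mapping of $M$ into $M'$ has the same $1$-jet as $H$. Its first three components form an automorphism of $M$. Composing with the inverse, we obtain a holomorphic mapping $(Z,T(Z))$ of $M$ into $M'$. The series $g=T-f$ satisfies $g(Z)=e^{2i\phi}\bar g(\zeta)$ on $\mathcal M$. Setting $\chi=0$ shows that $g$ is a real series in $(w_1,w_2)$. The coefficient of $z\chi$ then gives $g_{w_1}=0$, and that of $z^2\chi^2$ gives $w_2^2g'=g$. So $g=0$, contradicting the divergence of $f$. This proves (b). ∎

## §3. A reflection identity

No finite type assumption is made in this section.

**Lemma 3.1.** *Let $\mathbb K$ be a field of characteristic zero with derivations $L_j$. Let $\mathcal R\subset\mathbb K[[v_1,\dots,v_k]]$ be a subring stable under the $\partial/\partial v_i$ and under the $L_j$, which act on coefficients. Put $I=\{r\in\mathcal R:r(0)=0\}$, and let $r_1,\dots,r_m\in I$ be a maximal family with independent differentials at $0$.*

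*Split $v=(v',v'')$ so that $J=\det\partial(r_1,\dots,r_m)/\partial v'$ is nonzero at $0$. Let $v(u)=(Y(u),u)$, $Y(0)=0$, solve $r_1=\dots=r_m=0$. Then $r(v(u))=0$ for all $r\in I$, and $L_jY=0$ for all $j$.*

*Proof.* For $r\in I$, put $X_ir=\det\partial(r_1,\dots,r_m,r)/\partial(v',v''_i)$. By maximality, $X_ir\in I$. Moreover
$$(X_ir)(v(u))=J(v(u))\,\partial_{u_i}[r(v(u))].$$
So if some $r(v(u))$ were nonzero, there would be another of smaller order in $u$. This is impossible, since they all vanish at $u=0$.

Now apply $L_j$ to $r_i(v(u))=0$. Since $L_jr_i\in I$, we get $\partial_{v'}r_i\cdot L_jY=0$ for all $i$. Hence $L_jY=0$. ∎

If the coefficients of the $r_i$ lie in a subring of $\mathbb K$, then so do the coefficients of $Y(J(0)^2u)$. To see this, substitute $v=(J(0)\xi,J(0)^2u)$ and use Cramer's rule to solve for $\xi$.

**Lemma 3.2.** *Let $F(\varepsilon,u)$ be a formal mapping $(\mathbb C^2,0)\to(\mathbb C^{N'},0)$ with $\partial_uF\ne0$ and $\rho(F(\varepsilon,u),\bar F(\varepsilon,u'))=0$. Then $M'$ contains a curve.*

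*Proof.* Let $\mathfrak p\subset\mathbb C[[\varepsilon,t]]$ be the prime ideal of series vanishing at $t=F$. By (D), $\mathcal O=\mathbb C[[\varepsilon,t]]/\mathfrak p$ has dimension at least $2$. Choose monomials $t^\alpha$, $\alpha\in A$, forming a topological basis of $\mathcal O/\varepsilon\mathcal O$. Since $\varepsilon\notin\mathfrak p$, every element of $\mathcal O$ is uniquely of the form $\sum_{\alpha\in A}c_\alpha(\varepsilon)t^\alpha$. Write
$$\rho(t,s)\equiv\sum_{\alpha\in A}c_\alpha(\varepsilon,s)\,t^\alpha\mod\mathfrak p[[s]].$$

Every $u'$-coefficient of $\rho(t,\bar F(\varepsilon,u'))$ lies in $\mathfrak p$. By uniqueness $c_\alpha(\varepsilon,\bar F)=0$, that is, $c_\alpha\in\bar{\mathfrak p}\subset\mathbb C[[\varepsilon,s]]$. So $\rho$ lies in the ideal generated by $\mathfrak p$ and $\bar{\mathfrak p}$. Now take a nonconstant arc of $\mathcal O/\varepsilon\mathcal O$ and apply (C). ∎

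Let $\mathcal B\subset\mathbb C\{x\}$ be the algebra generated by the coefficients of the $L_j$ and their iterated $L$-derivatives. Let $\mathcal A\subset\mathbb C\{x,t,s\}$ be the algebra generated by $\mathcal B$ and $\mathbb C\{t,s\}$.

**Proposition 3.3.** *Suppose that $M'$ contains no curve, and let $(H_\nu)$ be a sequence of formal mappings sending $M$ into $M'$. Then there is $\sigma\in\mathcal A[\lambda_1,\dots,\lambda_q]^{N'}$ such that, for infinitely many $\nu$, some $\lambda_\nu\in\mathbb C[[\zeta]]^q$ satisfies*
$$\sigma(x,H_\nu,\bar H_\nu,\lambda_\nu)=0,\qquad\det\partial_t\sigma(x,H_\nu,\bar H_\nu,\lambda_\nu)\ne0 .$$

*Proof.* Fix a nonprincipal ultrafilter. Let $\mathbb K\supset\mathbb K_1$ be the ultrapowers of $K\supset K_1$, and let $H$ be the class of $(H_\nu)$. The constants of the $L_j$ in $\mathbb K$ form $\mathbb K_1$.

Apply Lemma 3.1 to the ring of all series $\sigma(x,H+v,\bar H,\lambda)\in\mathbb K[[v]]$. Here $\sigma$ is a polynomial over $\mathcal A$, and $\lambda$ is a tuple from the ultrapower of $\mathbb C[[\zeta]]$. If $m=N'$, we are done. Assume that $m<N'$.

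The coefficients of $v(u)$ lie in $\mathbb K_1$, and $\rho(H+v(u),\bar H)=0$. Hence each $u$-coefficient of $\rho(H+v(u),\bar H+v^*)$ vanishes at $v^*=0$. It is also a finite $\mathbb K_1$-linear combination of the series $(\partial_t^\beta\rho)(H,\bar H+v^*)$. After clearing denominators, it is therefore the conjugate of an element of $I$. Consequently
$$\rho\big(H+v(u),\bar H+\bar v(u')\big)=0.\tag{3.4}$$

Let $\sigma$ represent $(r_1,\dots,r_m)$. Let $J$ be its Jacobian determinant in $t'$, and $J^*$ the conjugate expression. By the implicit function theorem, the coefficients in (3.4) are the values at $(x,H,\bar H,\lambda,\bar\lambda)$ of elements of the Noetherian ring $\mathbb C\{x,t,s\}[\lambda,\lambda^*][1/JJ^*]$. Finitely many of these elements generate the same ideal as all of them. So there is an index $\nu$ for which the value $J_\nu$ of $J$ is nonzero and (3.4) holds in $K[[u,u']]$, with $H_\nu$ and the corresponding $v_\nu$.

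Restrict this identity to a real-analytic arc $x(\varepsilon)$ in $M$ along which $J_\nu\ne0$. Replace $u$ by $(\varepsilon^lu_1,0,\dots,0)$ with $l$ large, and similarly for $u'$. By the remark after Lemma 3.1, the denominators disappear. Lemma 3.2 now gives a curve in $M'$, a contradiction. ∎

## §4. Proof of Theorem 2.1

Call a pair $(\sigma,g)$ as in the theorem a *relation*.

**Step 1. A formal variety.** Apply Lemma 3.1, with $\mathbb K=K$, to the ring of all series $\sigma(x,f(Z)+v,g(\zeta))$ with $\sigma$ convergent and $g$ formal. Split $t=(t',t'')$ accordingly, and put $\delta=k-m$.

The coefficients $Y_\alpha$ of $Y$ lie in $K_1$, and $J(0)^{2|\alpha|}Y_\alpha\in R=\mathbb C[[Z]][[\chi]]$. Let $\Delta\in\mathbb C[[Z]]$ be the square of the coefficient of the lowest monomial in $\chi$ of $J(0)$, for some monomial order. Then $\Delta^{|\alpha|}Y_\alpha\in\mathbb C[[Z]]$. Thus
$$F(Z,u)=f(Z)+\big(Y(\Delta u),\Delta u\big)$$
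is a formal mapping, and
$$\sigma(x,F(Z,u),g(\zeta))=0\quad\text{for every relation }(\sigma,g).\tag{4.1}$$

Let $\mathfrak P\subset\mathbb C[[Z,t]]$ be the prime ideal of series vanishing at $t=F(Z,u)$. Expanding in $\chi$, we see that $\sigma(x,t,g(\zeta))\in\mathfrak P\,R[[t]]$ for every relation. In particular, the $t$-gradients of $\mathfrak P$ have rank at least $m$ at $t=f$, so $\dim\mathfrak P\le N+\delta$ by (D).

Convergent elements of $\mathfrak P$ lie in $\mathfrak p$. So it suffices to show that $\mathfrak P$ is generated by convergent series. By (B) and (D), this follows if $\mathfrak P$ vanishes on a holomorphic germ of generic rank $N+\delta$. We now construct such a germ.

**Step 2. Common differentials.** Put $E=(\Omega_Z\otimes K)\cap(\Omega_\zeta\otimes K)\subset\Omega_x$. This space is stable under the $L_j$ and the $\bar L_j$. By Lemma 1.1,
$$E=E_1\otimes K=E_2\otimes K,\qquad E_1\subset\Omega_Z,\quad E_2\subset\Omega_\zeta.\tag{4.2}$$
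Each $u$-coefficient of (4.1) is a convergent equation in $x$, $g(\zeta)$ and finitely many series in $Z$. Applying $d$, we find that every $u$-coefficient of
$$\sigma_s(x,F(Z,u),g(\zeta))\,dg\tag{4.3}$$
lies in $E$.

**Step 3. A candidate.** Take a Segre chain for which $y\mapsto Z^j(0,y)$ has generic rank $N$. Introduce variables $\mu=(\mu_0,\mu',\mu'')$, with $\mu_0\in\mathbb C$ and $\mu''\in\mathbb C^\delta$, and substitute $y=\mu_0(y^0+\mu')$. Let $x(\mu)=(Z(\mu),\zeta(\mu))$ be the last edge of the chain at $Z^0=0$. It has generic rank $\dim\mathcal M$.

For generic $y^0$, the series $\Delta(Z(\mu))$ is $\mu_0^a$ times a unit, for some $a$. The truncation $c(\mu)$ of $f''(Z(\mu))$ modulo $\mu_0^{a+1}$ is a polynomial. Put
$$\hat u(\mu)=\frac{c(\mu)+\mu_0^a\mu''-f''(Z(\mu))}{\Delta(Z(\mu))},\qquad\Psi(\mu)=F(Z(\mu),\hat u(\mu)).$$
Then $\hat u$ is a formal series with $\hat u(0)=0$, and $\Psi''=c+\mu_0^a\mu''$ converges. The mapping $(Z(\mu),\Psi(\mu))$ has generic rank $N+\delta$, and $\mathfrak P$ vanishes on it. It remains to prove that $\Psi'$ converges.

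**Step 4. Transport along the chain.** Let $D$ be an analytic derivation of $\mathbb C[[\mu]]$ with values in its fraction field. Extend it to $\mathbb C[[\mu,Z^0]]$ by (1.3). Each edge $\pi$, viewed as a function of $(\mu,Z^0)$, has generic rank $\dim\mathcal M$, so it pulls $R$ back injectively. Hence $\varphi\mapsto D(\varphi\circ\pi)$ defines a linear form on $\Omega_x$.

The form attached to the first edge kills $\Omega_Z$, because $D$ kills $\mathbb C[[Z^0]]$. So it kills $E$. Two consecutive edges share a vertex, so their forms agree on $\Omega_\zeta$ or on $\Omega_Z$. By (4.2) and induction, the form attached to the last edge kills $E$.

Apply this to the coefficients of (4.3), set $Z^0=0$, and substitute $u=\hat u(\mu)$. The substitution is legitimate once the finitely many denominators of $D(g\circ\zeta)$ are cleared. We obtain
$$\sigma_s\big(x(\mu),\Psi(\mu),g(\zeta(\mu))\big)\,D(g\circ\zeta)=0 .$$

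Now let $\sigma$ be the vector of the $m$ relations chosen in Step 1, and apply $D$ to $\sigma(x(\mu),\Psi,g\circ\zeta)=0$. Since $x(\mu)$ and $\Psi''$ converge, this gives
$$\sigma_{t'}(x(\mu),\Psi,g\circ\zeta)\,D\Psi'=0.$$
The series $\det\sigma_{t'}(x,F(Z,u),g)$ is nonzero, and $(x(\mu),\hat u(\mu))$ has generic rank $\dim\mathcal M+\delta$. So the matrix above is invertible, and $D\Psi'=0$. By Lemma 1.4, $\Psi'$ converges. ∎

## §5. Proofs of Theorem 2, Corollary 3 and Theorem 4

*Proof of Theorem 2 and Corollary 3.* Let $\mathfrak p$ be the ideal of Theorem 2.1 for $f=H$. By (A), $H=\Phi(Z,\hat u(Z))$ with $\Phi$ convergent and $p(Z,\Phi(Z,u))=0$ for all $p\in\mathfrak p$.

Theorem 2.1 gives $\rho(t,\bar H(\zeta))\in\mathfrak p\,R[[t]]$. Hence $\rho(\Phi(Z,u),\bar H(\zeta))=0$ on $\mathcal M$, and by conjugation $\rho(H(Z),\bar\Phi(\zeta,u'))=0$. Applying Theorem 2.1 to each $u'$-coefficient of $\rho(t,\bar\Phi(\zeta,u'))$, we get
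$$\rho\big(\Phi(Z,u),\bar\Phi(\zeta,u')\big)=0\quad\text{on }\mathcal M\times\mathbb C^q\times\mathbb C^q.$$
This proves Theorem 2. Corollary 3 follows by truncating $\hat u$. ∎

**Remark 5.1.** If $H$ diverges, then $\Phi$ depends on $u$. Restricting to a suitable real arc in $M$ and a line in $u$, we obtain a curve in $M'$ from Lemma 3.2. This recovers from [LM2] the fact that $H$ converges when $M$ is of finite type and $M'$ contains no curve.

*Proof of Theorem 4.* Suppose that there are mappings $H_\nu\ne H'_\nu$ with the same $\nu$-jet, for every $\nu$. They converge by Remark 5.1. Apply Proposition 3.3 to $f_\nu=(H_\nu,H'_\nu)$ and the target $M'\times M'$, and pass to a subsequence. Then all $f_\nu$ satisfy one system $\sigma$. Also, for a fixed linear form $\ell$, the function $h_\nu=\ell(f_\nu)$ is a nonzero component of $H_\nu-H_\nu'$. Expanding the equations in $z$ and using Artin's theorem, we may take $\lambda_\nu$ convergent.

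Fix a closed polydisc $U$ in the variables $(z,\zeta,t,s)$ near which $\sigma$ is holomorphic. For parameters $\zeta,s,\lambda,c$ and a complex line $\Lambda\subset\mathbb C^n$, consider the set
$$\{(z,t):\ z\in\Lambda,\ (z,\zeta,t,s)\in U,\ \sigma=0,\ \ell(t)=c\}.\tag{5.2}$$
These sets form a globally subanalytic family. By Gabrielov's uniform finiteness theorem [G1], [vdD], each has at most $p$ connected components, for some fixed $p$.

Fix $\nu$ and write $h=h_\nu$. For small $\zeta$, restrict $h(z,Q(z,\zeta))$ to a small disc in a line $\Lambda$. Suppose that the restriction is nonconstant and that $\det\partial_t\sigma$, evaluated along $f_\nu$, does not vanish identically on the disc. Each solution of $h=c$ at which this determinant is nonzero gives an isolated point of (5.2). So $h$ takes all but countably many values at most $p$ times on the disc. By Rouché's theorem, it has at most $p$ zeros there, counted with multiplicity.

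Take a Segre chain as in §4, and let $o_i$ be the vanishing order of $h\circ Z^i$ along $\{Z^0=0\}$. Then $o_0=\operatorname{ord}_0h$ and $o_j=0$. We claim that $o_{i-1}\le o_i+p$.

Use $\xi=z^i-z^{i-1}$ as the last variable of $Z^i$, and let $y'$ denote the earlier components of $y$. Then $Z^i=Z^{i-1}$ at $\xi=0$. Let $h^*(Z^0,y',\xi)$ be the part of $h\circ Z^i$ of degree $o_i$ in $Z^0$. For generic small $(Z^0,y',\xi^0)$,
$$\theta^{-o_i}\,h\big(Z^i(\theta Z^0,y',\eta\xi^0)\big)\longrightarrow h^*(Z^0,y',\eta\xi^0)\qquad(\theta\to0),$$
uniformly for $\eta$ in a fixed disc, and the limit is not identically zero. For small $\theta\ne0$, the functions on the left have at most $p$ zeros, because the edge $(Z^i,\zeta^i)$ is a submersion and the parameters are generic. By Hurwitz's theorem, the limit vanishes to order at most $p$ at $\eta=0$.

Hence some $\xi$-derivative of $h\circ Z^i$ of order at most $p$, taken at $\xi=0$, has order exactly $o_i$ in $Z^0$. This derivative is a combination, with holomorphic coefficients, of the functions $(\partial^\alpha h)\circ Z^{i-1}$ with $|\alpha|\le p$. As $Z^{i-1}$ is a submersion, these have order at least $o_{i-1}-p$. The claim follows.

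Therefore $\operatorname{ord}_0h_\nu\le jp$ for all $\nu$, a contradiction. ∎

## §6. The linearized system

In this section and the next, $M$ and $M'$ are as in Theorem 2.2, and $H\ne0$ is a formal mapping sending $M$ into $M'$. Since $M$ is not of finite type, $Q(z,\chi,0)=0$, so $w/\tau$ is a unit in $R$. Since $M$ is not Levi-flat, some $L_jQ_{z_k}$ is nonzero. In particular, the common constants of the $L_j$ and $\bar L_j$ are just $\mathbb C$.

By (C), some component of $\rho(H(Z),\bar H(\zeta))$ is nonzero in $\mathbb C[[Z,\zeta]]$. A suitable $\tau$-derivative $P$ of this component therefore satisfies
$$P=0,\qquad P_\tau\ne0,\qquad P_w\ne0\qquad\text{on }\mathcal M.\tag{6.0}$$

Let $K'\subset K$ be the field generated by $K_1$, $K_2$ and the series $\varphi(H,\bar H)$ with $\varphi\in\mathbb C[[t,s]]$. The first derivatives of $Q$ and $\bar Q$ are, up to sign, ratios of derivatives of $P$, so they lie in $K'$. Hence $K'$ is stable under the coordinate vector fields of both charts of $\mathcal M$, and it contains $\mathcal B$.

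**Proposition 6.1.** *The span $V_1\subset\Omega_Z$ of all $d(\partial^\alpha H_i)$ is finite-dimensional. There is a subspace $V_2\subset\Omega_\zeta$, stable under the $\partial_{\zeta_k}$, with $V_1\otimes K'=V_2\otimes K'$.*

*Proof.* Apply Proposition 3.3 to the constant sequence $H$, and apply $d$ to the resulting identity. This shows that $dH_i\in\Omega_\zeta\otimes K'$. The latter space is stable under the coordinate fields, so it contains $V_1\otimes K'$. Lemma 1.1, applied to the $\bar L_j$, now gives $V_2$. It equals $(V_1\otimes K)\cap\Omega_\zeta$, so it is stable under the $\partial_{\zeta_k}$.

Let $\omega=dH_i$. Since $\omega\in\Omega_\zeta\otimes K$, the elements $\bar L^\alpha\omega$ span a finite-dimensional space. So they lie in $V\otimes K$ for some finite-dimensional $V\subset\Omega_Z$. Let $\mathcal D$ be the $K$-space of differential operators in $\partial_Z$, with coefficients in $K$, which map $\omega$ into $V\otimes K$. It contains every $\bar L^\alpha$ and is stable under the $L_j$, acting on coefficients.

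Consider the symbols of degree $l$ of the operators of order at most $l$ in $\mathcal D$. By Lemma 1.1, the annihilator of this space of symbols is spanned by homogeneous polynomials $p(X,T)$, $(X,T)\in\mathbb C^n\times\mathbb C$, with coefficients in $K_1$. They satisfy $p(X,Q_z\cdot X)=0$. Applying $L_j$ with $L_jQ_z\ne0$ shows that $\partial_Tp$ satisfies the same equation, and iterating gives $p=0$. By induction on $l$, $\mathcal D$ contains all operators. Hence $V_1$ is finite-dimensional. ∎

Choose a basis $dy=(dy_1,\dots,dy_e)$ of $V_1$, the $y_i$ being derivatives of components of $H$. Choose also a basis $\beta$ of $V_2$. Define matrices by
$$\partial_{Z_k}dy=\Gamma_{1,k}\,dy,\qquad\partial_{\zeta_k}\beta=\Gamma_{2,k}\,\beta,\qquad dy=G\beta .$$
Here $\Gamma_{i,k}$ has entries in $K_i$, and $G\in GL_e(K')$. For a derivation $X$, put $\Gamma_1(X)=\sum X(Z_k)\Gamma_{1,k}$ and $\Gamma_2(X)=\sum X(\zeta_k)\Gamma_{2,k}$. Every vector field $X$ on $\mathcal M$ satisfies
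$$XG=\Gamma_1(X)G-G\,\Gamma_2(X).\tag{6.1}$$

We shall show in §7 that $\Gamma_1$ is regular singular along generic lines. The next lemma converts this into convergence.

**Lemma 6.2.** *Let $y\in\mathbb C[[\varepsilon]]^e$ satisfy $d(y')=\Gamma\,dy$ in $\Omega_\varepsilon$, where the system $U'=\Gamma U$ is regular singular. Then $dy=0$.*

*Proof.* Suppose not. By (E) we may discard components, and assume that the $dy_i$ are independent and $e\ge1$. By Lemma 1.4, $(y,y')=(\Phi,\Psi)(\varepsilon,\hat v)$, where $\partial_v(\Phi,\Psi)$ has generic rank $e$.

Since $dy=\partial_v\Phi\,d\hat v$, we can split $v=(v',v'')$ so that $\det\partial_{v'}\Phi$ has finite order $a$ along $\hat v$. Let $v^0$ be the Taylor polynomial of $\hat v$ of degree $2a+2$, and put $A=\partial_{v'}\Phi(\varepsilon,v^0)$. The substitution $v=v^0+(\varepsilon^{a+1}\xi,\varepsilon^{2a+2}\kappa)$ gives
$$\Phi=\Phi(\varepsilon,v^0)+\varepsilon^{a+1}A\eta,\qquad\eta=\xi+O(\varepsilon),$$
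with $\eta$ convergent. In the coordinates $(\varepsilon,\eta,\kappa)$, the rank condition shows that $\Psi$ does not depend on $\kappa$.

Hence the formal series $\hat\eta$ corresponding to $\hat v$ solves a system $\eta'=\varepsilon^{-b}\Xi(\varepsilon,\eta)$ with $\Xi$ convergent. Since $d\hat\eta$ and $dy$ are bases of the same space, the linearization of this system along $\hat\eta$ is regular singular. Some gauge transformation $T$ reduces the linearization to a simple pole, and by truncation we may take $T$ to have Laurent polynomial entries.

Substitute $\eta=\eta^0+\varepsilon^lT\tilde\eta$, where $l$ is large and $\eta^0$ is a Taylor polynomial of $\hat\eta$ of degree much larger than $l$. In the equation for $\tilde\eta$, the linear term has at most a simple pole, and the other terms have none. By (F), $\hat\eta$ converges. Then $dy=0$, a contradiction. ∎

## §7. Proofs of Theorems 2.2 and 1

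Along a Segre chain of $M$, the systems $\Gamma_1$ and $\Gamma_2$ are identified by $G$, but the order of $w$ never changes. We shall construct longer chains, whose two middle vertices lie in Zariski closures taken in the target. The identification will persist along these chains. The absence of curves in $M'$ will force the order to change.

### §7.1. Extended chains

Let $U_1$ be an $e\times e$ matrix of indeterminates. Extend the vector fields of $\mathcal M$ to $\mathcal K=K(U_1)$ by $XU_1=\Gamma_1(X)U_1$, and put $U_2=G^{-1}U_1$. By (6.1), $XU_2=\Gamma_2(X)U_2$. The fields $\mathcal K_1=K_1(U_1)$ and $\mathcal K_2=K_2(U_2)$ are the constants of the $L_j$ and of the $\bar L_j$, respectively.

Introduce an indeterminate $a_\varphi$ for each $\varphi\in\mathcal K_1$, an indeterminate $b_\psi$ for each $\psi\in\mathcal K_2$, and two matrices of indeterminates $W_1,W_2$. With $Z$ and $\zeta$ now independent variables, put
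$$\mathcal S_1=\mathbb C[[\zeta,t]][a,W_2],\qquad\mathcal S=\mathbb C[[t,s]][a,b],\qquad\mathcal S_2=\mathbb C[[s,Z]][b,W_1].$$
These rings correspond to the three edges of a chain $\zeta,\ (t,a),\ (s,b),\ Z$. They lie in $\mathcal T=\mathbb C[[\zeta,t,s,Z]][a,b,W_1,W_2]$.

Define $\operatorname{ev}:\mathcal T\to\mathcal K$ by restricting $(Z,\zeta)$ to $\mathcal M$ and by
$$t\mapsto H,\quad s\mapsto\bar H,\quad a_\varphi\mapsto\varphi,\quad b_\psi\mapsto\psi,\quad W_i\mapsto U_i.$$
Let $I_1,I,I_2$ be its kernels on $\mathcal S_1,\mathcal S,\mathcal S_2$. We localize all four rings at the kernel of $\operatorname{ev}$, keeping the same names.

The ring $\mathcal S$ carries commuting total derivatives. The derivation $D_{Z_k}$ sends $t_i$ to $a_{\partial_kH_i}$ and $a_\varphi$ to $a_{\partial_k\varphi}$, and kills $s$ and $b$. The derivation $D_{\zeta_k}$ is defined symmetrically. We regard the series $P$ of (6.0) as an element of $I$, namely an iterated $D_\tau$-derivative of a component of $\rho(t,s)$.

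Let $I^{(2)}$ be the set of $g\in I$ whose first total derivatives all lie in $I$. For $f\in I$, the values of the total derivatives of $f$ form a covector conormal to $\mathcal M$. Since $\mathcal M$ is a *hypersurface*, this covector is proportional to that of $P$. Hence
$$(D_\tau P)f-(D_\tau f)P\in I^{(2)}\qquad(f\in I).\tag{7.0}$$

Let $\nabla$ denote the gradient in $(t,a)$. Let $\mathcal N$ be the span of the vectors $\operatorname{ev}\nabla g$, $g\in I^{(2)}$, over the field $\operatorname{ev}(\mathcal S)$.

**Lemma 7.1.** *The space $\mathcal N$ is spanned by vectors with entries in $\mathcal K_1$.*

*Proof.* Put $\tilde L_j=D_{\chi_j}-(D_{\chi_j}P/D_\tau P)D_\tau$. Then $\operatorname{ev}\circ\tilde L_j=L_j\circ\operatorname{ev}$, so $\tilde L_j$ preserves $I$. The commutator of $\tilde L_j$ with a total derivative, or with a component of $\nabla$, is a multiple of $D_\tau$. So for $g\in I^{(2)}$ we have $\tilde L_jg\in I^{(2)}$ and $\operatorname{ev}\nabla\tilde L_jg=L_j\operatorname{ev}\nabla g$. Now apply Lemma 1.1. ∎

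Let $\mathfrak D_1$ be the set of derivations $\delta$ of $\mathcal S_1$ which obey the chain rule in $(\zeta,t)$, preserve $I_1$, and satisfy $\delta W_2=\Gamma_2(\delta)W_2$. They act on $\mathcal T$, killing the remaining variables. Define $\mathfrak D_2$ symmetrically.

There are many such derivations. Let $F\subset K$ be the field generated by the series in $(\zeta,H)$ and finitely many elements of $K_1$. Any derivation of $F$ obeying the chain rule extends to $F(U_2)$ with the prescribed rule, because the entries of $U_2$ are algebraically independent over $K$. It then extends to the field $\operatorname{ev}(\mathcal S_1)$, and lifts to an element of $\mathfrak D_1$.

Let $\partial\in\mathfrak D_1$ lift the field $\partial/\partial\tau$ of the chart $(z,\zeta)$, which preserves $\operatorname{ev}(\mathcal S_1)\supset K'$. Then $\operatorname{ev}(\partial P)=Q_\tau P_w\ne0$. For $\delta\in\mathfrak D_1\cup\mathfrak D_2$, put
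$$\delta^\natural=\delta-(\delta P/\partial P)\,\partial,$$
so that $\delta^\natural P=0$.

**Lemma 7.2.** *The ideal $\mathcal J=(I_1,I,I_2)\mathcal T$ is stable under every $\delta^\natural$.*

*Proof.* Clearly $\delta^\natural I_i\subset\mathcal J$ for $i=1,2$. By (7.0), it remains to show that $\delta g\in\mathcal J$ for $g\in I^{(2)}$. By symmetry we may assume $\delta\in\mathfrak D_1$.

The derivation $\delta$ induces one on $\operatorname{ev}(\mathcal S_1)$, a field which contains $\operatorname{ev}(\mathcal S)$. Apply the induced derivation to the identity $\operatorname{ev}g=0$. The terms coming from the variables $s$ and $b$ add up to $\sum_k\operatorname{ev}(\delta\zeta_k)\operatorname{ev}(D_{\zeta_k}g)$, which is $0$. So $\operatorname{ev}(\delta t,\delta a)$ is orthogonal to $\operatorname{ev}\nabla g$, and hence to all of $\mathcal N$.

By Lemma 7.1, $\nabla g\equiv\sum c_i\alpha_i$ modulo $I$. Here $c_i\in\mathcal S$, the nonzero entries of $\alpha_i$ are variables $a_\varphi$, and $\operatorname{ev}\alpha_i\in\mathcal N$. Thus $\alpha_i\cdot(\delta t,\delta a)$ is an element of $\mathcal S_1$ with value zero, so it lies in $I_1$. Hence $\delta g=\nabla g\cdot(\delta t,\delta a)\in\mathcal J$. ∎

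Let $\mathfrak q$ be the largest ideal contained in $\ker\operatorname{ev}$ and stable under all $\delta^\natural$. It contains $\mathcal J$. It is prime, being the intersection of the directed family of kernels of the homomorphisms
$$\operatorname{ev}\circ\exp(u_1\delta_1^\natural)\circ\dots\circ\exp(u_l\delta_l^\natural):\mathcal T\to\mathcal K[[u]].$$

Let $\mathcal O$ and $\mathcal C$ be the images of $\mathbb C[[\zeta,t]]$ and $\mathbb C[[\zeta,t,s,Z]]$ in $\mathcal T/\mathfrak q$. Then $\mathcal O$ is the ring of series in $(\zeta,H)$ on $\mathcal M$. The image of $\mathbb C[[Z,s]]$ is its conjugate $\bar{\mathcal O}$. The domain $\mathcal C$ is a quotient of $\mathcal O\hat\otimes\bar{\mathcal O}$, and $\rho(t,s)=0$ in $\mathcal C$.

Write $\dim\mathcal O=k+1$. As $H$ is nonconstant, some $\bar L_jH$ is nonzero, so $k\ge N$. By (D), the vectors $\operatorname{ev}\delta(\zeta,t,s,Z)$, $\delta\in\mathfrak D_1\cup\mathfrak D_2$, span a space of dimension $2k+2$. The corresponding vectors for the $\delta^\natural$ therefore span a space of dimension at least $2k+1$. Since the $\delta^\natural$ preserve $\mathfrak q$, (D) gives
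$$\dim\mathcal C\ge2k+1 .$$

**Lemma 7.3.** *No power of $w$ lies in $\tau\mathcal C$.*

*Proof.* Suppose that one does. Replacing $\mathcal O$ by its normalization and $\mathcal C$ by a finite extension, we may assume that $\mathcal O$ is normal. Let $\mathfrak m$ be its maximal ideal, and let $\eta=(\eta_1,\dots,\eta_k)$ be a system of parameters of $\bar{\mathcal O}/(w)$. Then $\mathcal C/(\mathfrak m,\eta)$ is Artinian, so $\mathcal C$ is finite over the normal domain $\mathcal O[[\eta]]$. The latter has dimension $2k+1$, so it embeds in $\mathcal C$.

Take a prime $\mathfrak n$ of $\mathcal C$ lying over $\mathfrak m\mathcal O[[\eta]]$. Then $\mathcal C/\mathfrak n$ is a $k$-dimensional quotient of $\bar{\mathcal O}/(w)$. So it equals $\bar{\mathcal O}/\bar{\mathfrak a}$ for some prime $\mathfrak a\subset\mathcal O$ minimal over $\tau$.

By going down, there is a prime $\mathfrak n'\subset\mathfrak n$ lying over $\mathfrak a\mathcal O[[\eta]]$. The prime $\mathfrak n'\cap\bar{\mathcal O}$ contains $w$ and is contained in $\bar{\mathfrak a}$, so it equals $\bar{\mathfrak a}$. Thus $\mathcal C/\mathfrak n'$ is a $2k$-dimensional quotient of the $2k$-dimensional domain $(\mathcal O/\mathfrak a)\hat\otimes(\bar{\mathcal O}/\bar{\mathfrak a})$. The two rings coincide, so $\rho(t,s)=0$ in the latter.

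Finally, $\mathcal O/\mathfrak a$ is finite over $\mathbb C[[\chi,t]]$ and has dimension $k>n$. So $t\ne0$ in $\mathcal O/\mathfrak a$. An arc of this ring along which $t\ne0$ gives a curve in $M'$ by (C), a contradiction. ∎

**Lemma 7.4.** *There are formal arcs $\zeta(\varepsilon)$ and $Z(\varepsilon)$, avoiding any prescribed nonzero series in $\zeta$ and in $Z$, such that $\operatorname{ord}\tau(\varepsilon)>\operatorname{ord}w(\varepsilon)$ and the pullback of $\Gamma_2$ by $\zeta(\varepsilon)$ is gauge equivalent to the pullback of $\Gamma_1$ by $Z(\varepsilon)$.*

*Proof.* Since $G$ has entries in $K'$, it has lifts $G_1$, $\tilde G$, $G_2$ to $\mathcal S_1$, $\mathcal S$, $\mathcal S_2$ which involve no $W_i$, and only variables $a_\varphi,b_\psi$ with $\varphi\in K_1$, $\psi\in K_2$. The identity $U_1=GU_2$ gives, modulo $\mathcal J$,
$$a_{U_1}=G_1W_2,\qquad a_{U_1}=\tilde G\,b_{U_2},\qquad W_1=G_2\,b_{U_2}.$$
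So $W_1\equiv G^*W_2$, where $G^*=G_2\tilde G^{-1}G_1$. Applying $X=\delta^\natural$, we get
$$XG^*=\Gamma_1(X)G^*-G^*\Gamma_2(X)\mod\mathfrak q.\tag{7.5}$$

Let $\mathcal C'\subset\mathcal T/\mathfrak q$ be generated over $\mathcal C$ by the finitely many variables $a,b$ occurring in $G^*$ and $P$. A tangent vector at the generic point of $\mathcal C'$ annihilates the gradients of those elements of $I_1$ and $I_2$ that involve only its variables. By the construction following Lemma 7.1, it is therefore a linear combination, over the fraction field of $\mathcal T/\mathfrak q$, of vectors given by elements of $\mathfrak D_1\cup\mathfrak D_2$. It also annihilates $P$, so it is a combination of the $\delta^\natural$. Thus (7.5) holds for every generic tangent vector.

Consequently there is a nonzero $c'\in\mathcal C'$ with the following property. If a homomorphism $\mathcal C'\to\mathbb C((\varepsilon))$ extends an arc of $\mathcal C$ and does not kill $c'$, then along it $G^*$ is defined, is invertible, and satisfies (7.5) with $X=d/d\varepsilon$. By [AM, Proposition 5.23], applied to the field of Puiseux series, there is a nonzero $c\in\mathcal C$ such that every arc not killing $c$ has such an extension, after ramifying $\varepsilon$. We may assume that $c$ is divisible by $\tau$, by $w$ and by the prescribed series.

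By Lemma 7.3, $w/\tau$ is not integral over $\mathcal C$. So $\tau/w$ and the maximal ideal of $\mathcal C$ generate a maximal ideal of $\mathcal C[\tau/w]$. In the completion at this ideal, $c$ is not a zero divisor, so there is an arc of the completion not killing $c$. Along it, $\operatorname{ord}(\tau/w)>0$. ∎

### §7.2. End of the proofs

*Proof of Theorem 2.2.* If $V_1=0$, then $H$ converges by Lemma 1.4. Otherwise let $\Delta\in R$ be the product of $\tau$ and denominators for $G$, $G^{-1}$, $\Gamma_1$ and $\Gamma_2$. Along any arc of $\mathcal M$ on which $\Delta\ne0$, we have $\operatorname{ord}w=\operatorname{ord}\tau$, and by (6.1) the pullbacks of $\Gamma_1$ and $\Gamma_2$ are equivalent.

For $p,p'\in\mathbb C^n$, the manifold $\mathcal M\cap\{z=pw\}$ is a graph over $\zeta$-space, and $\mathcal M\cap\{\chi=p'\tau\}$ is a graph over $Z$-space. For generic $p$, and then generic $p'$, $\Delta$ is nonzero on the curve in which they meet. So $\Gamma_1$ on the line $z=pw$ and $\Gamma_2$ on the line $\chi=p'\tau$ have the same Poincaré–Katz rank $\kappa$.

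Now lift arcs to these two graphs and use (E). Along every arc $\zeta(\varepsilon)$ avoiding a certain nonzero series, $\Gamma_2$ has rank $\kappa\operatorname{ord}\tau$. Along every arc $Z(\varepsilon)$ avoiding a certain nonzero series, $\Gamma_1$ has rank $\kappa\operatorname{ord}w$. Lemma 7.4 then forces $\kappa=0$.

The identities $d(\partial_{Z_k}y)=\Gamma_{1,k}\,dy$, and those expressing $dH$ in terms of $dy$, follow from finitely many instances of (1.2). So they restrict to the line $z=pw$ for generic $p$. By Lemmas 6.2 and 1.4, $H$ converges on this line for all $p$ in a nonempty Zariski open set. Baire's theorem then gives bounds $|H_{(l)}(p,1)|\le C^l$ for the homogeneous parts $H_{(l)}$ of $H$, uniformly for $p$ in some ball. By the Cauchy estimates, $H$ converges. ∎

*Proof of Theorem 1.* Sufficiency follows from Remark 5.1 if $M$ is of finite type at $0$, and from Theorem 2.2 otherwise.

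If $M'$ contains a curve $\gamma$, then $\gamma(f(Z_1))$ sends $M$ into $M'$ for every formal series $f$ with $f(0)=0$, as noted in [BER, Remark 2.3]. If $M$ is Levi-flat, then $M=\{\operatorname{Im}w=0\}$ in normal coordinates. The curve selection lemma gives a nonconstant real-analytic arc $\gamma$ in $M'$ through $0$, and $\gamma(f(w))$ sends $M$ into $M'$ for every such $f$ with real coefficients. In both cases a nonzero component of $\gamma$ is a power of a local coordinate, so the mapping diverges when $f$ does. ∎

**Closing remark.** Theorem 4 is proved here for formal mappings with fixed base points and for sources of finite type. I have not proved the corresponding statement for smooth CR mappings, which [LMR] obtains for Nash targets, nor for the hypersurfaces of Theorem 2.2.
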